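\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\uS}{\underline S}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Aut}{Aut}
\title{Stability of the Calabi flow in the critical norm\\ and convergence on K\"ahler surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
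\begin{document}
\maketitle

\begin{abstract}
Consider the K\"ahler class of an extremal metric in complex dimension $n\ge2$. We prove that if a metric in this class solves the extremal equation up to an error which is small in $L^n$, then its Calabi flow exists for all time and the modified flow converges exponentially fast to an extremal metric. We assume no symmetry and no bound on the potential, the curvature tensor or the Sobolev constant. When $n=2$, every weak Calabi flow in the class is smooth after a finite time and converges in the same way.
\end{abstract}

\section{Introduction}
Let $M$ be a compact connected K\"ahler manifold of dimension $n\geq2$, and let $\omega$ be an extremal metric. Put
\[
\cH=\{\vp\in C^\infty(M,\mathbb R)\mid\omega_\vp=\omega+\ddb\vp>0\},\qquad \mu_\vp=\omega_\vp^n\Big/\int_M\omega^n,\qquad\mu=\mu_0,
\]
and write $\|\cdot\|_{p,\vp}$ for the norm of $L^p(\mu_\vp)$. Let $E$ be the Monge--Amp\`ere energy, the primitive of $\int\dot\vp\,d\mu_\vp$ vanishing at $0$. Apart from auxiliary functions, potentials are normalized by $E=0$. With $S(\vp)$ the scalar curvature and $\uS$ its mean, the Calabi flow \cite{Cal} is
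\[
\frac{\partial\vp}{\partial t}=S(\vp)-\uS .
\]
It decreases the Calabi energy $Ca(\vp)=\|S(\vp)-\uS\|_{2,\vp}^2$.

Set $\theta=S(0)-\uS$. The extremal vector field is $Z=g^{i\bar j}\theta_{\bar j}\partial_i=X+\sqrt{-1}Y$, and its potential for $\omega_\vp$ is $\theta_\vp=\theta+Z(\vp)$. This function is real exactly when $\vp$ is $Y$-invariant. Let $\sigma_t$ and $\tau_s$ be the flows of $X$ and $Y$. For $g\in\Aut_0(M)$, let $g\cdot\vp$ be the potential of $g^*\omega_\vp$. Then $\rho(t)=\sigma_t\cdot0$ is a Calabi flow. For any Calabi flow $\vp(t)$, the modified flow $\psi(t)=\sigma_{-t}\cdot\vp(t)$ solves
\[
\frac{\partial\psi}{\partial t}=f(\psi):=S(\psi)-\uS-\re\theta_\psi .
\]
Exponential convergence will always mean exponential convergence in every $C^k$ norm.

Chen conjectured that the Calabi flow exists for all time. Donaldson \cite{Don} conjectured that a flow which does so converges to the canonical metric whenever there is one. Stability near a constant scalar curvature (cscK) metric is due to Chen--He \cite{CH}; see also He \cite{He1} and Chen--Sun \cite{CS}. Huang--Zheng \cite{HZ} treated extremal metrics. They proved long time existence for potentials which are bounded in $C^{2,\alpha}$, uniformly K\"ahler and small in $L^2$. They proved exponential convergence when the data are also invariant under a maximal compact group of automorphisms. He--Zeng \cite{HeZ} started the flow from metrics which are $L^\infty$-close to a smooth one. The small energy theorems of \cite{TW,LZ,LWZ0} require additional control of the geometry.

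Building on Chen--Cheng \cite{CC}, Li--Zhang--Zheng \cite{LZZ} proved long time existence and convergence for $Y$-invariant data, provided that $S$ stays bounded in $L^p$ \emph{along the flow} for some $p>n$. On surfaces, Li--Wang--Zheng \cite{LWZ1,LWZ2} proved extension under a Sobolev bound. They also proved long time existence and geometric convergence below an energy threshold, for classes in the controlled cone; that cone is nonempty only on rational surfaces. On the other hand, the preprint \cite{OAI} constructs a finite time singularity in the Fubini--Study class of $\mathbb{CP}^{10}$. So some hypothesis on the initial metric is needed in general.

Our first theorem reaches the scale invariant exponent $p=n$, with a hypothesis at time zero only.

\begin{thm}\label{main}
There is $\ep=\ep(M,\omega)>0$ such that, if $\vp_0\in\cH$ and
\[
\|S(\vp_0)-\uS-\theta_{\vp_0}\|_{n,\vp_0}<\ep,
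\]
then the Calabi flow from $\vp_0$ exists for all time, and the modified flow converges exponentially to an extremal metric.
\end{thm}

On surfaces, convergence needs no hypothesis on the initial data. The weak Calabi flow of Streets \cite{St} and Berman--Darvas--Lu \cite{BDL} is defined for all time on the completion $\cE^2$ of $\cH$. It agrees with the smooth flow for as long as the latter exists. In cscK classes it converges in the distance $d_1$, by \cite{BDL,CC}.

\begin{thm}\label{surf}
Suppose $n=2$.
\begin{enumerate}
\item[(i)] For every $\vp_0\in\cE^2$, the weak Calabi flow is smooth after a finite time, and the modified flow converges exponentially to an extremal metric. In particular this holds for every smooth flow which exists for all time.
\item[(ii)] There is $\ep>0$ such that, if $\vp_0\in\cH$ and $Ca(\vp_0)<Ca(0)+\ep$, then the flow is smooth for all $t\geq0$.
\end{enumerate}
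\end{thm}

Part (i) proves the above conjecture of Donaldson in complex dimension two.

Both theorems pass through a condition on local potentials. Let $B_r\subset\mathbb C^n$ be the ball of radius $r$ about $0$. Call a K\"ahler metric $\omega'$ \emph{$(\delta,r_0)$-flat} if, for all $x\in M$ and $0<r\le r_0$, there is a holomorphic embedding $\Phi:B_1\to M$ with $\Phi(0)=x$ such that
\[
r^{-2}\Phi^*\omega'=\ddb u,\qquad \big|u-|z|^2\big|\le\delta .
\]
The charts are allowed to become more and more eccentric as $r\to0$.

\begin{thm}\label{flat}
There is $\delta=\delta(n)>0$ with the following property. For each $r_0>0$ there is $\ep>0$ such that the conclusion of Theorem \ref{main} holds whenever $\omega_{\vp_0}$ is $(\delta,r_0)$-flat and $\sup|\vp_0|<\ep$.
\end{thm}

By interpolation, the data of \cite{HZ} are small in $C^2$, and hence flat below a fixed scale. So Theorem \ref{flat} contains the existence and convergence theorems of \cite{HZ}, without the invariance assumption.

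\begin{rmk}
We do not exclude finite time singularities on surfaces when the initial energy is large, and we do not prove Theorem \ref{surf} for $n\geq3$. The exponent $n$ is critical: for a fixed bump $\zeta$, the potentials $r^2\zeta(z/r)$ give an error of order at most $r^{2n/p-2}$ in $L^p$, which tends to zero when $p<n$. We do not prove that the flow can blow up under such a weaker hypothesis.
\end{rmk}

In Section 2 we use convexity to make the entropy small. Section 3 deduces flatness from this. Sections 4 and 5 treat the flow, and Section 6 treats surfaces.

\section{Distance estimates}
We begin with the known results that will be used.

\smallskip\noindent
(A) \emph{Geodesics} \cite{Ch,Dar,BDL}. The completion of $\cH$ for the distance $d_p$ is $\cE^p$, and $\Aut_0(M)$ acts on it by isometries. We write $d=d_2$. The space $(\cE^2,d)$ is CAT(0). One has
\[
d_p(u,v)^p\le C\int|u-v|^p(d\mu_u+d\mu_v),
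\]
and $d_1$-convergence implies $L^1$-convergence. The energy $E$ is affine along geodesics, and the $d_1$-distance between two geodesics is convex.

Let $\cH_\Delta$ be the set of $\omega$-psh functions with bounded Laplacian. For $u,v\in\cH_\Delta$, let $\log_uv$ be the initial velocity of the geodesic $\gamma:[0,1]\to\cE^p$ from $u$ to $v$. It is increasing in $v$, and
\begin{gather*}
\inf(v-u)\le\log_uv\le v-u,\\
\|\log_uv\|_{p,u}=d_p(u,v),\qquad\int\log_uv\,d\mu_u=E(v)-E(u).
\end{gather*}
If $u,v\in\cH$, then $\log_uv$ under $\mu_u$ and $-\log_vu$ under $\mu_v$ have the same distribution. In this case $\gamma$ is the $C^1$-limit of smooth $\ep$-geodesics. These solve $(\ddot\gamma-|\partial\dot\gamma|^2)\mu_\gamma=\ep\mu$ and have uniformly bounded gradient and Laplacian.

\smallskip\noindent
(B) \emph{The K-energy} \cite{BB,BBEGZ,BDL}. Write $\mu_\vp=e^F\mu$ and $H(\vp)=\int F\,d\mu_\vp$. For a closed real $(1,1)$-form $\beta$, let $\underline\beta$ be the mean of its trace, and let $J_\beta$ be the primitive of $\int\dot\vp(\tr_\vp\beta-\underline\beta)d\mu_\vp$ vanishing at $0$. It is $d_1$-continuous, $|J_\beta|\le C(1+d_1(0,\cdot))$, and $J_\omega\ge0$.

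The K-energy $K=H+J_{-\Ric(\omega)}$ is $d_1$-lower semicontinuous and convex along geodesics. Every $v\in\cE^p$ is a $d_p$-limit of smooth potentials along which $K$ tends to $K(v)$. A set on which $d_1(0,\cdot)$ and $K$ are bounded is $d_1$-precompact. For $u,v\in\cH$,
\begin{equation}\label{sub}
K(v)\ge K(u)-\int(S(u)-\uS)\log_uv\,d\mu_u .
\end{equation}
The analogous tangent inequality holds for $K+J_\beta$ when $\beta\ge0$.

\smallskip\noindent
(C) \emph{Entropy} \cite[Theorem 3.4]{DGL}. Put $n'=n/(n-1)$ and $\hat\vp=\vp-\sup\vp$. A bound on $H(\vp)$ gives constants $c,C>0$ with $\int e^{c|\hat\vp|^{n'}}d\mu\le C$ and $\|\hat\vp\|_{n',\vp}\le C$.

\smallskip\noindent
(D) \emph{Minimizers} \cite[Section 3]{He2}, \cite{BB}. The set $\cO$ of extremal potentials is $\Aut_0(M)\cdot0$. Let $\cG\subset\Aut_0(M)$ be the subgroup preserving $Z$. Every minimizer of the modified K-energy among the $Y$-invariant elements of $\cE^1$ is smooth and lies in $\cG\cdot0$.

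\smallskip
Put $a^2=Ca(0)$. The Futaki invariant and the Futaki--Mabuchi form \cite{FM} do not depend on the metric, so
\[
\int(S(\vp)-\uS)\theta_\vp\,d\mu_\vp=\int\theta_\vp^2\,d\mu_\vp=a^2 .
\]
Consequently $K(\sigma_t\cdot v)=K(v)-a^2t$, and
\begin{equation}\label{id}
\|f(\vp)\|_{2,\vp}^2=Ca(\vp)-a^2+\|\im\theta_\vp\|_{2,\vp}^2 .
\end{equation}
The curve $\rho$ is a geodesic of speed $a$. By \eqref{sub}, $-a^2t\geq K(\vp)-Ca(\vp)^{1/2}(d(\vp,0)+at)$ for all $t>0$. This gives the known bound $Ca\ge a^2$.

We need a modified K-energy on potentials which are not invariant. For $v,w\in\cH_\Delta$, the largest $\omega$-psh minorant $P$ of $\min(v,w)$ lies in $\cH_\Delta$, and $d_1(v,w)=E(v)+E(w)-2E(P)$ \cite{Dar}. Comparing both $\log_uv$ and $\log_uw$ with $\log_uP$, we get from (A)
\begin{equation}\label{lip}
\|\log_uv-\log_uw\|_{1,u}\le d_1(v,w).
\end{equation}
Hence $\Theta(v)=\int\theta\,\log_0v\,d\mu$ extends to a Lipschitz function on $\cE^1$. Set
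\[
\tilde K=K+\Theta,\qquad A_0=\max|\theta| .
\]

\begin{lem}\label{theta}
For $\vp\in\cH$,
\begin{gather}
0\le\tilde K(\vp)\le\int f(\vp)\log_\vp0\,d\mu_\vp,\label{Kf}\\
\big\|(|\re\theta_\vp|-A_0)_+\big\|_{n,\vp}\le C(n)\,\|\im\theta_\vp\|_{n,\vp}.\label{riesz}
\end{gather}
On $Y$-invariant potentials, $\tilde K$ is the modified K-energy.
\end{lem}

\begin{proof}
Let $\gamma$ be the $\ep$-geodesic from $0$ to $\vp$. Integration by parts gives
\[
\frac d{dt}\int\dot\gamma\,\theta_\gamma\,d\mu_\gamma=\int(\ddot\gamma-|\partial\dot\gamma|^2)\theta_\gamma\,d\mu_\gamma=O(\ep).
\]
Thus $\Theta(\vp)=-\int\re\theta_\vp\log_\vp0\,d\mu_\vp$, and \eqref{Kf} follows from \eqref{sub} applied at both ends. For invariant $\vp$, the same identity shows that $\Theta$ is the primitive of $\int\dot\vp\,\theta_\vp\,d\mu_\vp$. This proves the last assertion.

Next let $P(w)$ be a smooth subharmonic function on $\mathbb C$, and put $I(t)=\int P(\theta_\gamma)d\mu_\gamma$. Integrating by parts twice,
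\[
I'=\int\dot\gamma\,P_{w\bar w}(\theta_\gamma)\big(|\partial\theta_\gamma|^2-|\bar\partial\theta_\gamma|^2\big)d\mu_\gamma .
\]
Since $\theta$ is real, $I'(0)=0$. On the product of $M$ with a strip, the form $\Omega=\omega+\ddb\gamma$ is K\"ahler. Its volume form is a constant multiple of the product volume form, and $\vartheta=\theta+Z\gamma$ is the potential of $Z$. Therefore
\[
\Delta_\Omega P(\vartheta)=2\re\operatorname{div}\big(P_w(\vartheta)Z\big)+P_{w\bar w}(\vartheta)\big(|\partial\vartheta|_\Omega^2-|Z|_\Omega^2\big).
\]
As $Z$ is tangent to $M$, integration over $M$ gives $I''=\ep\int\Delta_\Omega P(\vartheta)\,d\mu\ge-C\ep$. Letting $\ep\to0$, we obtain
\begin{equation}\label{jensen}
\int P(\theta_\vp)\,d\mu_\vp\ge\int P(\theta)\,d\mu .
\end{equation}
By mollification this holds for every continuous subharmonic $P$.

We choose $P$ in the manner of Pichorides' proof of M.~Riesz's inequality \cite{Pi}. Let $P(w)=-\re w^n$ for $|\arg w|\le3\pi/(2n)$, and $P(w)=0$ elsewhere. It is subharmonic and vanishes on the negative real axis. By homogeneity, $P(w)\le C|\im w|^n-\frac12(\re w)_+^n$. Applying \eqref{jensen} to $P(\pm w-A_0)$ gives \eqref{riesz}.
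\end{proof}

By approximation, $\tilde K\geq0$ on all of $\cE^1$.

\begin{lem}\label{limit}
Suppose that $v_j\to v$ in $d_1$, that $\tilde K(v_j)\to0$, and that $v$ is $Y$-invariant. Then $v=g\cdot0$ for some $g\in\cG$. Moreover $H(g^{-1}\cdot v_j)\to0$ and $d_{n'}(v_j,v)\to0$.
\end{lem}

\begin{proof}
By semicontinuity $\tilde K(v)=0$, so (D) gives $g$. Since $\Theta$ is continuous, $K(v_j)\to K(v)$. The potentials $w_j=g^{-1}\cdot v_j$ tend to $0$ in $d_1$, and $K(w_j)=K(v_j)-K(v)\to0$. Hence $H(w_j)\to0$.

By (C), the functions $e^{c|w_j|^{n'}}$ are bounded in $L^2(\mu)$ for some $c>0$. They tend to $1$ in measure. The inequality $xy\le(x\log x-x+1)+(e^y-1)$ yields
\[
c\int|w_j|^{n'}d\mu_{w_j}\le H(w_j)+\int\big(e^{c|w_j|^{n'}}-1\big)d\mu\longrightarrow0 .
\]
Also $w_j\to0$ in $L^{n'}(\mu)$, so $d_{n'}(w_j,0)\to0$ by (A).
\end{proof}

The next proof cuts geodesics at unit length, as in Darvas--Rubinstein \cite{DR}.

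\begin{prop}\label{weak}
Suppose $\|S(\vp_j)-\uS-\theta_{\vp_j}\|_{n,\vp_j}\to0$, and put $A=|\uS|+A_0$. After passing to a subsequence and acting on each $\vp_j$ by an element of $\cG$,
\begin{equation}\label{hyp}
d_1(\vp_j,0)\to0,\qquad H(\vp_j)\to0,\qquad\big\|(|S(\vp_j)|-A)_+\big\|_{n,\vp_j}\to0 .
\end{equation}
\end{prop}

\begin{proof}
The last limit follows from \eqref{riesz}. The hypothesis is $\cG$-invariant, so we may assume
\[
D_j:=d_{n'}(\vp_j,0)\le d_{n'}(\vp_j,\cG\cdot0)+1/j .
\]
Let $v_j$ be the point at $d_{n'}$-distance $\min(1,D_j)$ from $0$ on the geodesic from $0$ to $\vp_j$. Along this geodesic $K$ is convex and $\Theta$ is linear. By \eqref{Kf} and H\"older's inequality, $\tilde K(v_j)\le\|f(\vp_j)\|_{n,\vp_j}\to0$. By (B), a subsequence of $v_j$ converges in $d_1$ to some $v$.

Since $\tau_s$ fixes $0$, the convexity of $d_1$ gives
\[
d_1(\tau_s\cdot v_j,v_j)\le d_1(\tau_s\cdot\vp_j,\vp_j)\le|s|\,\|\im\theta_{\vp_j}\|_{1,\vp_j}\to0 .
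\]
So $v$ is invariant, and Lemma \ref{limit} gives $d_{n'}(v_j,\cG\cdot0)\to0$. But this distance is at least $\min(1,D_j)-1/j$. Thus $D_j\to0$, so $v_j=\vp_j$ for large $j$ and $v=0$. Lemma \ref{limit} then gives $H(\vp_j)\to0$.
\end{proof}

\section{Flatness at all scales}
Our aim in this section is the following estimate.

\begin{prop}\label{elliptic}
Given $A,\delta>0$, there is $r_0>0$ with the following property. If $\vp_j\in\cH$ satisfy \eqref{hyp}, then $\vp_j\to0$ uniformly, and $\omega_{\vp_j}$ is $(\delta,r_0)$-flat for large $j$.
\end{prop}

We use three standard facts, for which see \cite{GZ}.
\begin{itemize}
\item There is $\alpha>0$ such that $\int e^{-\alpha\chi}d\mu\le C$ for all $\omega$-psh $\chi$ with $\sup\chi=0$. The local version holds on compact subsets of $B_1$, for psh $\chi\leq0$ with $\sup_{B_{1/2}}\chi\ge-1$.
\item (Ko\l odziej) A bound on $e^F$ in $L^2$ bounds $\hat\vp$ uniformly. If in addition $e^F\to1$ in $L^1$, then $\hat\vp\to0$ uniformly.
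\item A psh function $w$ vanishing on the boundary of a ball satisfies $\sup|w|\le C\|\det w_{i\bar j}\|_{L^2}^{1/n}$.
\end{itemize}
The use of an auxiliary Monge--Amp\`ere equation as a barrier comes from Chen--Cheng \cite{CC}; see also \cite{GPT}.

\begin{lem}\label{barrier}
Let $\vp\in\cH$ and $A\ge1$, and put $Q=A+(A+1)n+1$. Let $h\ge0$ be continuous and $D\subset M$ closed, with
\[
\|h\|_{n,\vp}+Q\,\mu_\vp(D)^{1/n}<\ep\le1 .
\]
Then there is $\chi\in\cH$ with $\sup\chi=0$ and $\ep\tr_\vp\omega_\chi\ge h$, such that every smooth $U$ with $\Delta_\vp U\ge-h-A-A\tr_\vp\omega$ satisfies
\[
U\le\sup_{M\setminus D}\big(U-(A+1)\hat\vp\big)-\ep\chi .
\]
\end{lem}

\begin{proof}
Choose a smooth positive $k\ge h+Q1_D$ with $\|k\|_{n,\vp}=\ep$. By Yau's theorem we can solve $\omega_\chi^n=(k/\ep)^n\omega_\vp^n$. The arithmetic--geometric mean inequality gives $\ep\tr_\vp\omega_\chi\ge k$. Hence
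\[
\Delta_\vp\big(U+\ep\chi-(A+1)\hat\vp\big)\ge k-h-A-(A+1)n ,
\]
which is positive on $D$. So the maximum is attained outside $D$. Now use $\chi,\hat\vp\le0$.
\end{proof}

For a smooth strictly psh function $u$ on a ball, write $\Delta_u=u^{i\bar k}\partial_i\partial_{\bar k}$ and $F_u=\log\det u_{i\bar k}$. Let $\Delta$ be this operator for $u=|z|^2$. The next lemma takes the place of a Harnack inequality.

\begin{lem}\label{hartogs}
On a ball, suppose that $u_j\to|z|^2$ uniformly and that $e^{|F_{u_j}|}\to1$ in every $L^q$, $q<\infty$. Let $G_j$ be smooth, uniformly bounded above, and convergent in measure to a bounded function $G$. Suppose $\Delta_{u_j}G_j\ge-g_j$, where $g_j\ge0$ is continuous and tends to $0$ in every $L^q$, $q<\infty$.

Then $\Delta G\ge0$ as a distribution. If $G$ is continuous, then $G_j\le G+o(1)$ uniformly on compact sets.
\end{lem}

\begin{proof}
Write $F_j=F_{u_j}$. The cofactor matrices $c_j=e^{F_j}(u_j^{i\bar k})$ are divergence free. By Bedford--Taylor continuity, $\tr c_j\to n$ weakly. The nonnegative functions $\tr c_j-n(\det c_j)^{1/n}$ therefore tend to $0$ weakly, and hence in $L^1_{loc}$. Since $\det c_j=e^{(n-1)F_j}\to1$, it follows that $c_j\to I$ in $L^1_{loc}$.

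Take a smooth convex nondecreasing function $\Gamma$ which is constant near $-\infty$, equals the identity on the range of $G$, and has $\Gamma'\le1$. For a test function $\zeta\ge0$,
\[
\int\Gamma(G_j)\,c_j^{i\bar k}\zeta_{i\bar k}\ge-\int\zeta g_je^{F_j} .
\]
In the limit this gives $\int G\Delta\zeta\ge0$.

Now let $G$ be continuous. Suppose that, along a subsequence, $z_j\to z_0$ and $G_j(z_j)\ge G(z_0)+3c$ with $c>0$. Take a closed ball $B$ of radius $r$ about $z_0$ on which $G\le G(z_0)+c$. The measure of $D_j=B\cap\{G_j\ge G(z_0)+2c\}$ tends to $0$. Fix $\Lambda$ with $\Lambda r^2>\sup_j\sup G_j-G(z_0)$. Choose smooth positive functions $k_j\ge g_j+(\Lambda+1)1_{D_j}$ which tend to $0$ in $L^{4n}$. By \cite{CKNS}, there is a smooth psh $w_j$ with $\det(w_j)_{i\bar k}=k_j^ne^{F_j}$ on $B$ and $w_j=0$ on $\partial B$. Then $w_j\to0$ uniformly and $\Delta_{u_j}w_j\ge nk_j$. Consider
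\[
G_j+w_j-\Lambda\big(u_j-2\re\langle z,z_0\rangle+|z_0|^2\big).
\]
The bracket tends uniformly to $|z-z_0|^2$. So this function is at least $G(z_0)+3c-o(1)$ at $z_j$. It is at most $G(z_0)+2c+o(1)$ on $\partial B$ and outside $D_j$. Its maximum is therefore attained at an interior point lying in $D_j$. There its $\Delta_{u_j}$-Laplacian is positive, a contradiction.
\end{proof}

Call a pair $(u,b)$ of smooth functions on $B_1$ \emph{$\delta$-admissible} if $u$ is strictly psh, $b\le0$ is psh, and
\[
\big|u-|z|^2\big|\le\delta,\qquad|F_u|\le\delta^2-b,\qquad|\Delta_uF_u|\le\Delta_ub .
\]
The last condition is unchanged by linear changes of coordinates and by rescaling $u$. Since $\sup_{B_r}b$ is convex in $\log r$,
\begin{equation}\label{circles}
\sup_{B_r}b\ge\frac{\log(1/r)}{\log2}\,\sup_{B_{1/2}}b\qquad(r\le1/2).
\end{equation}
We shall iterate the next lemma, following Caffarelli's scheme \cite{Caf}. A complex version of that scheme, for densities uniformly close to $1$, is due to Cheng--Xu \cite{CX}.

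\begin{lem}\label{step}
There are $\kappa,\delta_0\in(0,1/4)$, depending only on $n$, with the following property. Let $\delta\le\delta_0$, and let $(u,b)$ be $\delta$-admissible with $\sup_{B_{1/2}}b\ge-\delta^3$. Then there are a complex linear map $T$ with $B_{\kappa^{3/2}}\subset TB_1\subset B_{\kappa^{1/2}}$ and a pluriharmonic function $P$ such that
\[
\Big(\kappa^{-2}u\circ T-P,\ \ b\circ T-\sup_{B_1}b\circ T\Big)
\]
is $\delta$-admissible.
\end{lem}

\begin{proof}
It suffices to fix $\kappa$ and show that, for any sequence of such pairs with $\delta\to0$, the conclusion holds along a subsequence. We omit the index and write $F=F_u$. On compact subsets of $B_1$, the integral of $e^{-\alpha b/\delta^3}$ is bounded. So $b/\delta^2\to0$, $F/\delta\to0$ and $e^{|F|}\to1$ in every $L^q(B_{3/4})$.

\emph{The determinant.} The functions $G^\pm=(\pm F+b)/\delta^2$ satisfy $G^\pm\le1$ and $\Delta_uG^\pm\ge0$. Put $W=e^{G^+}$, so that $\Delta_uW\ge W|\partial G^+|_u^2$. Let $c$ be the cofactor matrix, which is bounded in $L^1_{loc}$. For a cut-off function $\zeta$,
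\[
\int\zeta W|\partial G^+|_u^2e^F\le\int Wc^{i\bar k}\zeta_{i\bar k}\le C .
\]
We also have $|\partial G^+|^2\le|\partial G^+|_u^2\,\Delta u$ and $We^{-F}=e^{(1-\delta^2)G^++b}\le e$. By the Cauchy--Schwarz inequality,
\[
\Big(\int\zeta|\partial W|\Big)^2\le C\int\zeta\,We^{-F}\Delta u\le C\int\zeta\Delta u\le C .
\]
So a subsequence of $W$ converges almost everywhere. Since $G^\pm\ge-1+2b/\delta^2$, we get $G^\pm\to\pm h$ in measure for some $h$ with $|h|\le1$. By Lemma \ref{hartogs}, $h$ is harmonic and
\begin{equation}\label{Fh}
|F-\delta^2h|\le o(\delta^2)-b\qquad\text{on }B_{1/2}.
\end{equation}

\emph{The potential.} Put $v=(u-|z|^2)/\delta$, so $|v|\le1$. The arithmetic--geometric mean inequality gives
\[
\Delta v\ge F/\delta,\qquad\Delta_u(-v)\ge-F/\delta .
\]
By the first inequality, $\Delta v$ has locally bounded mass. So a subsequence converges in $L^1_{loc}$ to some $v_\infty$. Apply Lemma \ref{hartogs} to $-v$, and also to $v$ with $|z|^2$ in place of $u$. We find that $v_\infty$ is harmonic and that $v\to v_\infty$ uniformly on $B_{1/2}$.

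\emph{Rescaling.} Write $v_\infty=P_0+L+O(|z|^3)$, where $P_0$ is a pluriharmonic polynomial and $L$ is a traceless Hermitian form. All constants here depend only on $n$. The form $|z|^2+\delta L$ has determinant $1+O(\delta^2)$. So there is a linear map $T_0=I+O(\delta)$ with
\[
(|z|^2+\delta L)\circ T_0=(1+O(\delta^2))|z|^2,\qquad\log|\det T_0|^2=-\delta^2h(0).
\]
Put $T=\kappa T_0$ and $\tilde u=\kappa^{-2}(u-\delta P_0)\circ T$. Then $F_{\tilde u}=F\circ T-\delta^2h(0)$. By \eqref{Fh}, on $B_1$ we have
\[
\big|\tilde u-|z|^2\big|\le(C\kappa+o(1))\delta,\qquad|F_{\tilde u}|\le(C\kappa+o(1))\delta^2-b\circ T .
\]
Fix $\kappa$ with $C\kappa<1/4$. By \eqref{circles}, $\sup_{B_1}b\circ T\ge-C(\kappa)\delta^3\ge-\delta^2/2$ for small $\delta$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{elliptic}]
Write $\mu_{\vp_j}=e^{F_j}\mu$. By Pinsker's inequality, $e^{F_j}\to1$ in $L^1$. Also $\vp_j\to0$ in $L^1$, so $\sup\vp_j\to0$. We can therefore choose $c_j\to0$ such that
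\[
D_j=\{|F_j|\ge c_j\}\cup\{\hat\vp_j\le-c_j\}
\]
satisfies $\mu_{\vp_j}(D_j)\to0$. We have $\Delta_{\vp_j}F_j=-S(\vp_j)+\tr_{\vp_j}\Ric(\omega)$. Apply Lemma \ref{barrier} to $\pm F_j$, with $h_j=(|S(\vp_j)|-A)_+$ and a sufficiently large fixed constant. This gives $\ep_j\to0$ and $\chi_j$ such that
\begin{equation}\label{global}
|F_j|\le o(1)-\ep_j\chi_j,\qquad\ep_j\tr_{\vp_j}\omega_{\chi_j}\ge h_j .
\end{equation}
In particular $e^{F_j}$ is bounded in $L^2$, so $\vp_j\to0$ uniformly.

At each $x\in M$ take coordinates in which $\omega=\ddb\xi$ and $\xi=|z|^2+O(|z|^3)$, with smooth bounds uniform in $x$. The function
\[
b_j=\ep_j(\chi_j+\xi)+A(\vp_j+\xi)
\]
is psh, and $\Delta_{\vp_j}b_j\ge|S(\vp_j)|$. For $r_0$ small, define on $B_1$
\[
u(z)=r_0^{-2}(\xi+\vp_j)(r_0z),\qquad b(z)=b_j(r_0z)-\sup_{B_{r_0}}b_j .
\]
The supremum of $\chi_j$ on $B_{r_0/2}$ is bounded below uniformly in $j$ and $x$. Hence
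\[
b(z)=\ep_j\chi_j(r_0z)+O(r_0^2)+o(1),\qquad F_u(z)=F_j(r_0z)+O(r_0).
\]
Put $\delta_1=\min(\delta_0,\kappa^2\delta)$. Choose first $r_0$ small and then $j$ large. By \eqref{global}, the pair $(u,b)$ is $\delta_1$-admissible and $\sup_{B_{1/2}}b\ge-\delta_1^3/3$.

We claim that Lemma \ref{step} can be applied indefinitely. After $k$ steps, the composite map $T_k$ satisfies
\[
B_{e^{-3s}}\subset T_kB_1\subset B_{e^{-s}},\qquad s=\tfrac k2\log(1/\kappa).
\]
The function $N(t)=\sup_{|z|<e^t}b(T_kz)$ is convex and nonpositive for $t\le s$. Write $l=\log2$. By \eqref{circles}, $N(-l)\ge-\frac13\delta_1^3(l+3s)/l$. Convexity then gives
\[
N(0)-N(-l)\le\frac l{l+s}|N(-l)|\le\frac{\delta_1^3}3\cdot\frac{l+3s}{l+s}\le\delta_1^3 .
\]
This is the hypothesis on $b\circ T_k-N(0)$ needed for the next step, so the claim holds.

We have obtained the required charts at the scales $r_0\kappa^k$, with error $\delta_1$. Restricting them gives all intermediate scales, with error at most $\kappa^{-2}\delta_1\le\delta$.
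\end{proof}

\section{Long time existence}
We use three results of Chen--He \cite{CH}.
\begin{itemize}
\item The flow continues as long as its Ricci curvature is bounded.
\item Bounds on $|\vp|$ and $|\Ric(\omega_\vp)|$ give uniform equivalence of $\omega_\vp$ with $\omega$, and $C^{3,\alpha}$ bounds on $\vp$.
\item From uniformly K\"ahler data bounded in $C^{3,\alpha}$, the flow exists for a uniform time, with uniform $C^k$ bounds at positive times.
\end{itemize}
We also use that the flow does not increase $d$ \cite{CaCh}. In particular $d(\psi(t),0)$ is nonincreasing.

\begin{lem}\label{local}
There is $\eta_0(n)>0$ such that the following holds. Let $u$ be smooth and strictly psh near $\overline{B_1}$, with $|u-|z|^2|\le\eta_0$ and $|\Rm(\ddb u)|\le\eta_0$. Then on $B_{1/2}$ we have $C^{-1}I\le(u_{i\bar k})\le CI$ and $\|u\|_{C^{3,1/2}}\le C$, where $C=C(n)$.
\end{lem}

\begin{proof}
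The Chern--Lu inequality gives $\Delta\log\Delta u\ge-C\eta_0\Delta u$. Put $\zeta=1-|z|^2$. At the maximum of $\log\Delta u+u+2\log\zeta$ we get $(1-C\eta_0)\Delta u\le C\zeta^{-2}$. Hence $\zeta^2\Delta u\le C$ on $B_1$. It follows that $F_u\le C$ and $|\Delta F_u|\le C$ on $B_{7/8}$.

The function $u-|z|^2/2$ has a local minimum in $B_{1/2}$, and there $F_u\ge-n\log2$. Harnack's inequality and linear estimates now bound $F_u$ in $C^{1,1/2}(B_{3/4})$. So the Hessian is bounded above and below. The Evans--Krylov estimate in the form of \cite{Wa}, followed by Schauder estimates, completes the proof.
\end{proof}

The next statement is of pseudolocality type. Its last step is a small data argument for the biharmonic heat equation, as in \cite{KL,HeZ}.

\begin{prop}\label{smooth}
There are $\delta,\eta>0$, depending only on $n$, such that the Calabi flow from any $(\delta,r_0)$-flat metric exists on $[0,\delta r_0^4]$ and satisfies $|\Rm|\le\eta t^{-1/2}$ there.
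\end{prop}

\begin{proof}
Fix a small $\eta$, and suppose that the assertion fails for a sequence $\delta_j\to0$. The initial metrics are smooth, and the flows continue while the curvature is bounded. So there is a first time $t_j\le\delta_jr_{0,j}^4$ at which $t^{1/2}|\Rm|=\eta$ at some point $x_j$. Take a chart at $x_j$ of scale $(t_j/\delta_j)^{1/4}$, and rescale parabolically so that $t_j=1$.

We obtain flows on $B_{R_j}\times[0,1]$, where $R_j=\delta_j^{-1/4}$. They have potentials $|z|^2+w_j$ with $\partial_tw_j=S$ and $|w_j(\cdot,0)|\le\delta_j^{1/2}$. Moreover
\[
|\Rm|\le\eta t^{-1/2},\qquad|\Rm|(0,1)=\eta,\qquad|w_j|\le\delta_j^{1/2}+C\eta t^{1/2}.
\]
Fix a point $(z,t)$ with $t>0$. For large $j$, Lemma \ref{local} applies on the ball of radius $t^{1/4}$ about $z$, at all times in $[t/2,t]$. After rescaling to unit size, $w_j$ is bounded in $C^{3,1/2}$ in space and $\partial_tw_j$ is bounded. By interpolation, its spatial derivatives up to order three are H\"older continuous in space and time. The equation has the form
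\[
\partial_tw_j=-g^{i\bar k}g^{p\bar q}(w_j)_{i\bar kp\bar q}+g^{-1}*g^{-1}*g^{-1}*\nabla^3w_j*\nabla^3w_j .
\]
Regard it as a homogeneous linear parabolic equation for $w_j$ with H\"older coefficients. The interior Schauder estimate bounds a $C^{4,\alpha}$ norm of $w_j$ by $C(n)\sup|w_j|$.

A subsequence therefore converges, locally with four spatial derivatives, to a solution $w$ on $\mathbb C^n\times(0,1]$. Put $N=\sup t^{-1/2}|w|$. Then $N\le C\eta$, and the same estimate gives $|\nabla^kw|\le CNt^{(2-k)/4}$ for $k\le4$. Hence
\[
|\partial_tw+\Delta^2w|\le CN^2t^{-1/2}.
\]
The biharmonic heat kernel is bounded in $L^1$, and $w\to0$ uniformly as $t\to0$. Duhamel's formula gives $|w|\le CN^2t^{1/2}$, that is, $N\le CN^2$. For $\eta$ small this forces $w=0$, which contradicts $|\Rm|(0,1)=\eta$.
\end{proof}

From now on $\delta$ is this constant, and $T_0=\delta r_0^4$.

\begin{cor}\label{compact}
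Fix $r_0$ and $t\in(0,T_0]$. As $\vp_0$ ranges over the $(\delta,r_0)$-flat potentials with $|\vp_0|\le1$, the potential $\psi(t)$ stays in a $C^\infty$-compact subset of $\cH$. If also $d(\vp_0,0)\to0$, then $\psi(t)\to0$ in $C^\infty$.
\end{cor}

\begin{proof}
Since $t^{-1/2}$ is integrable, Proposition \ref{smooth} bounds both the potential and the curvature on $[t/2,t]$. The results of Chen--He give compactness. The last assertion follows from $d(\psi(t),0)\le d(\vp_0,0)$.
\end{proof}

\section{Exponential decay}
The following argument is that of Huang--Zheng \cite{HZ}. The identity \eqref{id} allows us to drop their invariance assumption.

\begin{prop}\label{exp}
There is a closed $C^5$-ball $\cN$ about $0$ in $\cH$ such that the flow from any $\vp_0\in\cN$ exists for all time, and the modified flow converges exponentially to an extremal metric.
\end{prop}

\begin{proof}
From a small $C^5$-ball $\mathcal V$, the flow exists for a uniform time $t_1$, with uniform $C^k$ bounds on $[t_1/2,t_1]$. Suppose also that $d(\vp_0,0)$ is small. By compactness and the monotonicity of $d(\psi(t),0)$, the potential $\psi(t)$ is then as $C^5$-close to $0$ as we wish on this interval. In particular it lies in $\mathcal V$. Repeating the argument gives long time existence, with the same bounds and closeness for all $t\ge t_1/2$.

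Let $\mathcal D=\bar\partial\nabla^{1,0}$ and $f=f(\psi)$. The variation of the scalar curvature is $\dot S=-\re\mathcal D^*\mathcal Df+\re\langle\partial S,\partial f\rangle$. Hence
\[
\frac d{dt}\|f\|_{2,\psi}^2=-2\|\mathcal Df\|^2_{2,\psi}+2\int f\big(\re\langle\partial\re\theta_\psi,\partial f\rangle-Xf\big)d\mu_\psi .
\]
The expression in parentheses is a multiple of the Poisson bracket of $\im\theta_\psi$ and $f$. So the last integral vanishes.

Let $u$ be a real function of mean zero in the kernel of $\mathcal D$ at $\omega$. Put $u_\psi=u+(\nabla^{1,0}_\omega u)(\psi)$. The invariance of the Futaki character and of the Futaki--Mabuchi form gives
\[
\int\big(f-\sqrt{-1}\im\theta_\psi\big)u_\psi\,d\mu_\psi=0 .
\]
By \eqref{id} and $Ca\ge a^2$, we have $\|\im\theta_\psi\|_{2,\psi}\le\|f\|_{2,\psi}$. Taking real parts,
\[
\Big|\int fu\,d\mu_\psi\Big|\le C\|\psi\|_{C^1}\|f\|_{2,\psi}\|u\|_{2,0}.
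\]
Also $\int f\,d\mu_\psi=0$. So the projection of $f$ onto the real kernel of $\mathcal D$ at $\omega$ is small compared with $f$. Since $\psi$ is $C^5$-small, the elliptic estimate at $\omega$ gives $\|\mathcal Df\|_{2,\psi}\ge c\|f\|_{2,\psi}$.

Thus $f$ decays exponentially in $L^2$, and by interpolation in every $C^k$. Hence $\psi(t)$ converges exponentially to a potential with $f=0$. By \eqref{id} this potential minimizes $Ca$, so it is extremal.
\end{proof}

\begin{proof}[Proof of Theorems \ref{flat} and \ref{main}]
In Theorem \ref{flat} we have $d(\vp_0,0)\le C\ep$. For small $\ep$, Corollary \ref{compact} gives $\psi(T_0)\in\cN$, and Proposition \ref{exp} applies.

Suppose Theorem \ref{main} fails for a sequence $\vp_j$ whose errors tend to zero. The group $\cG$ commutes with the modified flow. So by Proposition \ref{weak} we may assume \eqref{hyp}. Proposition \ref{elliptic} then shows that Theorem \ref{flat} applies to $\vp_j$ for large $j$. This is a contradiction.
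\end{proof}

\section{K\"ahler surfaces}
Now let $n=2$, so that $n'=2$. The slope of $K$ at $v\in\cE^2$ is
\[
|\partial K|(v)=\sup_{w\ne v}\frac{(K(v)-K(w))_+}{d(v,w)} .
\]
By \eqref{sub}, it is at most $Ca(v)^{1/2}$ for $v\in\cH$. Testing with $w=\rho(t)$ and letting $t\to\infty$ shows that it is always at least $a$.

We recall the properties of the weak flow $\vp(t)$ \cite{Ma,St,BDL}. It is continuous, commutes with $\Aut_0(M)$, and does not increase $d$. Its slope $s(t)$ is nonincreasing, and finite for $t>0$. For $t>0$, $K(\vp(t))$ is locally Lipschitz. Almost everywhere, the flow has speed $s(t)$ and $\frac d{dt}K=-s(t)^2$. Finally, for $w\in\cE^2$ and $h>0$,
\begin{equation}\label{evi}
\tfrac12d(\vp(t+h),w)^2-\tfrac12d(\vp(t),w)^2\le h\big(K(w)-K(\vp(t+h))\big).
\end{equation}

\begin{lem}\label{near}
There are $\ep_1,r_0>0$ with the following property. If $\vp_0\in\cH$, $d(\vp_0,0)<\ep_1$ and $Ca(\vp_0)<a^2+\ep_1$, then $\omega_{\vp_0}$ is $(\delta,r_0)$-flat, $|\vp_0|\le1$, and $\psi(T_0)\in\cN$.
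\end{lem}

\begin{proof}
By Proposition \ref{elliptic} and Corollary \ref{compact}, it suffices to verify \eqref{hyp} with $A=|\uS|+A_0$ whenever $d(\vp_j,0)\to0$ and $Ca(\vp_j)\to a^2$. By \eqref{sub}, $K(\vp_j)\to0$, and hence $H(\vp_j)\to0$.

By \eqref{lip}, $\log_{\rho(1)}\vp_j$ tends to $\log_{\rho(1)}0=-\sigma_1^*\theta$ in $L^1(\mu_{\rho(1)})$. The $L^2$ norms $d(\rho(1),\vp_j)$ tend to $a$, so the convergence holds in $L^2$. Put $q_j=\log_{\vp_j}\rho(1)$. By the equality of distributions in (A),
\[
\|q_j\|_{2,\vp_j}\to a,\qquad\|(|q_j|-A_0)_+\|_{2,\vp_j}\to0 .
\]
On the other hand, \eqref{sub} gives
\[
\int(S(\vp_j)-\uS)q_j\,d\mu_{\vp_j}\ge K(\vp_j)-K(\rho(1))\to a^2 .
\]
Therefore $\|S(\vp_j)-\uS-q_j\|_{2,\vp_j}\to0$, which proves \eqref{hyp}.
\end{proof}

To apply this to the weak flow, we need smooth approximations which do not increase the slope. We construct them by solving a smoothed version of one step of the minimizing movement scheme of \cite{St}.

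\begin{lem}\label{approx}
If $v\in\cE^2$ has finite slope $s$, then there are $\vp_j\in\cH$ with $d(\vp_j,v)\to0$ and $\limsup Ca(\vp_j)\le s^2$.
\end{lem}

\begin{proof}
Fix $w\in\cH$ and $\lambda>0$. Fix $C_0>0$ with $\beta=\Ric(\omega)+C_0\omega>0$. For $B>1$, let $\cU\subset C^{2,1/2}(M)/\mathbb R$ be the open set of $u$ with norm less than $B$ and $\omega_u>\omega/B$. We represent its elements by normalized potentials.

Put $q(u)=\log_uw$. This map is continuous from $\overline\cU$, with the $C^2$ topology, to $L^2(\mu)$. Indeed, if $u_i\to u$, then the geodesics converge uniformly. Their convexity in time gives $\limsup q(u_i)\le q(u)$ pointwise. These functions are uniformly bounded, and $\int q(u_i)d\mu_{u_i}=0=\int q(u)d\mu_u$. The continuity follows.

Let $q_k(u)$ be the image of $q(u)$ under the heat operator of $\omega$ at time $1/k$, minus its $\mu_u$-mean. Since $\overline\cU$ is compact in $C^2$, we have $q_k\to q$ in $L^2$ uniformly on $\overline\cU$. For $u\in\overline\cU$ and $t\in[0,1]$, solve successively
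\[
\Delta_uG=t\big(\tr_u\beta-\underline\beta+\lambda q_k(u)\big),\qquad\omega_{u'}^n=e^{C_0u'+G}\omega^n .
\]
By Schauder theory and the Aubin--Yau theorem, $(u,t)\mapsto u'$ is a compact continuous map into $C^{2,1/2}/\mathbb R$. It is identically zero when $t=0$. A fixed point is smooth and satisfies
\begin{equation}\label{res}
S(u)-\uS=(1-t)(\tr_u\beta-\underline\beta)-t\lambda q_k(u).
\end{equation}

We bound the fixed points by constants independent of $B$ and $t$, for $k$ large depending on $B$. Put
\[
K_t=K+(1-t)J_\beta=H+tJ_{-\Ric(\omega)}+(1-t)C_0J_\omega .
\]
The tangent inequality and \eqref{res} give, as $k\to\infty$,
\begin{equation}\label{res2}
K_t(u)+t\lambda\,d(u,w)^2\le K_t(w)+o(1).
\end{equation}
Since $J_\omega\ge0$ and $J_{-\Ric(\omega)}\ge-C(1+d(u,w))$, we get $H(u)\le C$. By (C), $\int|\hat u|d\mu_u\le C$. Hence $\sup u=-E(\hat u)\le C$, and so $q_k(u)\ge-C$. Writing $\mu_u=e^F\mu$, we obtain $\Delta_uF\ge-C-C\tr_u\omega$.

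The set $D=\{F\ge L\}\cup\{\hat u\le-L\}$ has uniformly small $\mu_u$-measure when $L$ is large. Lemma \ref{barrier}, with $h=0$, therefore bounds $e^F$ in $L^2$. Hence $|u|\le C$ and $|q_k(u)|\le C$.

We can now use the estimates of Chen--Cheng \cite{CC}. They state that if $\Delta_uF=f_0+\tr_u\beta_0$, with the function $f_0$, the form $\beta_0$ and the entropy all bounded, then $\omega_u\ge C^{-1}\omega$ and $u$ is bounded in every $W^{4,p}$. So for large $B$ there is no fixed point on $\partial\cU$. By the homotopy invariance of the Leray--Schauder degree, there is a fixed point $u$ at $t=1$.

For this $u$, \eqref{res} and \eqref{res2} give
\begin{gather*}
Ca(u)^{1/2}=\lambda\,d(u,w)+o(1),\\
\lambda\,d(u,w)^2\le K(w)-K(v)+s\,d(u,w)+s\,d(w,v)+o(1).
\end{gather*}
Let $k\to\infty$, and then let $w\to v$ with $K(w)\to K(v)$. We obtain smooth $u$ with $Ca(u)^{1/2}\le s+o(1)$ and $d(u,v)\le s/\lambda+o(1)$. Finally let $\lambda\to\infty$.
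\end{proof}

\begin{lem}\label{asym}
Along any weak flow, $s(t)\to a$. Moreover there is $v\in\cG\cdot0$ with $d(\psi(t),v)\to0$.
\end{lem}

\begin{proof}
We have $d(\psi(t),0)\le D_0:=d(\vp_0,0)$, so $K(\psi(t))\ge-aD_0$. Also $\frac d{dt}K(\psi(t))=a^2-s(t)^2\le0$. Hence $s(t)\to a$, and $K(\psi(t))\le K(\psi(1))$ for $t\ge1$.

For $w\in\cH$, the first variation formula \cite{Ch} gives
\[
\frac d{dr}\,\frac12d(\rho(r),w)^2=-\Theta(\sigma_{-r}\cdot w).
\]
Its integrated form extends to $w\in\cE^2$ by continuity. Combining it with \eqref{evi} for $w=\rho(t)$, we obtain almost everywhere
\[
\frac d{dt}\,\frac12d(\vp(t),\rho(t))^2\le-\tilde K(\psi(t)).
\]
So there are $t_j\to\infty$ with $\tilde K(\psi(t_j))\to0$. By (B) we may assume that $\psi(t_j)\to v$ in $d_1$.

We claim that $v$ is $Y$-invariant. We may suppose $a>0$. Put $s_j=s(t_j/2)$. Choose $R_j\to\infty$ with $R_j\le t_j/2$ and $R_j^2(s_j^2-a^4s_j^{-2})\to0$. Let $\Gamma_j:[-R_j,R_j]\to\cE^2$ be the geodesic joining the two points $\sigma_{-t_j}\cdot\vp(t_j\pm R_j)$. Each of these points is within $R_js_j$ of $\psi(t_j)$. The K-energy drops by at least $2R_ja^2$ between them, so they are at least $2R_ja^2/s_j$ apart. The CAT(0) inequality gives
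\[
d(\Gamma_j(0),\psi(t_j))^2\le R_j^2(s_j^2-a^4s_j^{-2})\to0 .
\]

Extend $\sigma$ to a holomorphic action of $\mathbb C$, and put $\Psi_j(z)=\sigma_{-z}\cdot\Gamma_j(\re z)$. The map $(x,z)\mapsto\sigma_{-z}(x)$ pulls $\omega$ back to $\omega+\ddb\rho(-\re z)$. Hence $\Psi_j$ is $\omega$-psh on $M\times\{|\re z|<R_j\}$.

By the convexity of $d$ and of $K$, we have $d(\Psi_j(z),0)\le D_0$ and $K(\Psi_j(z))\le K(\psi(1))$. So all $\Psi_j(z)$ lie in one $d_1$-compact set. The maps $\Psi_j$ are equicontinuous, because $\Gamma_j$ has speed at most $s_j$ and the action is uniformly continuous on this set. A subsequence converges locally uniformly to a map $\Psi:\mathbb C\to\cE^1$ with $\Psi(0)=v$.

For every smooth volume form $\nu$, the function $z\mapsto\int\Psi(z)d\nu$ is bounded and subharmonic on $\mathbb C$. It is therefore constant. Thus $\Psi\equiv v$. On the imaginary axis $\Psi(z)=\sigma_{-z}\cdot v$, and these automorphisms are the $\tau_s$. This proves the claim.

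Lemma \ref{limit} now gives $v\in\cG\cdot0$ and $d(\psi(t_j),v)\to0$. Since $v$ is stationary for the modified flow, $d(\psi(t),v)$ is nonincreasing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{surf}]
(i) By Lemma \ref{asym}, after acting by an element of $\cG$, there is $t_0$ with $d(\psi(t_0),0)<\ep_1$ and $s(t_0)^2<a^2+\ep_1$. Approximate $\psi(t_0)$ by smooth potentials as in Lemma \ref{approx}. By Lemma \ref{near} and Corollary \ref{compact}, their modified flows at time $T_0$ lie in a $C^\infty$-compact subset of $\cN$. They converge in $d$ to $\psi(t_0+T_0)$, which therefore belongs to $\cN$. Now apply Proposition \ref{exp}.

(ii) We claim that, for small $\ep\in(0,\ep_1)$, no $v$ with $|\partial K|(v)^2<a^2+\ep$ satisfies
\[
\ep_1/4\le d(v,\cO)\le\ep_1/2 .
\]
Otherwise Lemma \ref{approx} and the action of $\Aut_0(M)$ produce $\vp_j\in\cH$ with
\[
d(\vp_j,0)<\ep_1,\qquad d(\vp_j,\cO)\ge\ep_1/5,\qquad Ca(\vp_j)\to a^2 .
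\]
Fix $t\in(0,T_0]$ with $at<\ep_1/5$. By Lemma \ref{near} and Corollary \ref{compact}, a subsequence of the flows $\vp_j(t)$ converges smoothly. The limit minimizes $Ca$, so it lies in $\cO$. But $d(\vp_j,\vp_j(t))\le t\,Ca(\vp_j)^{1/2}\to at$, a contradiction. This proves the claim.

Now let $Ca(\vp_0)<a^2+\ep$. The slope of the weak flow stays below $(a^2+\ep)^{1/2}$. The function $d(\vp(t),\cO)$ is continuous, and it tends to zero by Lemma \ref{asym}. By the claim it is always less than $\ep_1/4$, in particular at $t=0$. So Lemma \ref{near} applies to $g\cdot\vp_0$ for some $g\in\Aut_0(M)$. By Propositions \ref{smooth} and \ref{exp}, the flow from $g\cdot\vp_0$ is smooth for all time. Hence so is the flow from $\vp_0$.
\end{proof}

\end{document}
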